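# Uniqueness and Attraction of the Microscopic Shock in the Asymmetric Simple Exclusion Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study shocks between densities $\rho_-<\rho_+$ in the asymmetric simple exclusion process. Derrida, Goldstein, Lebowitz and Speer conjectured that there is only one invariant shock measure, up to a random shift of viewpoint. We prove this for measures under which the two densities exist almost surely, and show by an example that this condition cannot be dropped. We show further that the shock is reached from every initial configuration with these densities, whether it is observed from a second class particle or from an intrinsic location. The same shock is found in the open system at phase coexistence and on a ring with a slow bond. The arguments for the infinite system use no exact solution, and they also give the existence of sharp invariant shocks for exclusion processes with longer jumps.

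## 1. Introduction

Hydrodynamic equations describe a large system of particles through a few densities, and say nothing about its state on the microscopic scale. Where the densities vary smoothly, local equilibrium supplies the missing information. At a shock it does not, and one would like to know whether the densities on the two sides determine what lies between them. For a viscous conservation law the answer is classical: the traveling wave is unique up to translation and attracts its integrable perturbations [1]. Here we consider the same question for a stochastic model, the asymmetric simple exclusion process (ASEP).

A configuration of the ASEP [2] is an element $\eta$ of $\{0,1\}^{\mathbb Z}$. Particles jump onto empty neighboring sites, to the right at rate $p>1/2$ and to the left at rate $q=1-p$. We put $\gamma=p-q$. The Bernoulli measures $\nu_r$ are stationary, with current $j(r)=\gamma r(1-r)$, and on the Euler scale the density obeys [3]

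$$\partial_t n+\partial_x j(n)=0. \tag{1.1}$$

Local equilibrium holds where $n$ is continuous [4]. For $0\le\rho_-<\rho_+\le1$, a jump from $\rho_-$ to $\rho_+$ travels with velocity $V=\gamma(1-\rho_--\rho_+)$. Its position fluctuates, so its structure must be observed from a random location.

For product initial data, Ferrari, Kipnis and Saada [5] and Ferrari [6] showed that such locations exist, and that the position of a second class particle is one of them. A measure $\hat\lambda$, invariant for the process seen from that particle, was found explicitly in [7,8]. With $(T\eta)(x)=\eta(x-1)$, it satisfies

$$\lim_{k\to\pm\infty}T^{-k}\hat\lambda=\nu_{\rho_\pm}. \tag{1.2}$$

We write $\hat\mu$ for the measure obtained by replacing the second class particle with a hole.

Derrida, Goldstein, Lebowitz and Speer [9] called two measures *shift equivalent* if they differ by a random translation. They called $\mu$ an *invariant shock measure* if it has the asymptotics (1.2) and its evolution $\mu_t$ is shift equivalent to $\mu$ for all $t$. By computing certain translation sums, and using a criterion whose proof they deferred, they identified $\hat\mu$ with two other shocks. One is obtained by counting the second class particle as a particle, and the other occurs in the open system with $p=1$. They conjectured that all invariant shock measures are shift equivalent, that $\hat\mu$ is the long time limit studied in [5,6], and that the shock caused by a slow bond on a ring [10] is the same one.

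The later work known to us concerns special initial or stationary states. Several shocks with product initial data are treated in [11]. Martin, Sly and Zhang [12] proved convergence as seen from a second class particle for $p=1$ and homogeneous Bernoulli data. Shocks stationary in their own frame have been constructed for the stochastic Burgers and KPZ equations [13,14], with convergence in [13] for data joining two constants. For the open ASEP, the macroscopic shock profile was derived in [15], and Schmid and Yang [16] obtained sharp estimates for the location of the shock and for the configuration outside a window around it. For longer jumps, Bramson and Mountford [17] constructed stationary shocks when $\rho_-=0$ and $\rho_+=1$.

In this paper we settle the conjectures above and treat arbitrary initial data. Section 2 states the results. In Section 3 we show that a macroscopic shock becomes microscopically sharp. Uniqueness is proved in Section 4 and convergence in Section 5. Section 6 contains the counterexample to the literal form of the uniqueness conjecture, and Section 7 deals with finite systems and longer jumps.

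## 2. Viewpoints and invariant shocks

We describe a configuration by a height function $h$, with $h(x)-h(x-1)=\eta(x)$, interpolated linearly. Unless we say otherwise, $h(0)=0$ at time zero. Let

$$\Lambda(x)=\max(\rho_-x,\rho_+x),\qquad \Delta=\rho_+-\rho_-,$$

and let $S_*$ be the set of configurations for which $h(x)/x\to\rho_\pm$ as $x\to\pm\infty$.

As in [9], fix an irrational $\rho_*\in(\rho_-,\rho_+)$, and let $\ell(\eta)$ be the integer minimizing $h(x)-\rho_*x$. Put $\kappa=\min(\rho_+-\rho_*,\rho_*-\rho_-)$. Two measures are shift equivalent exactly when they agree on translation invariant sets [18,19]. For measures on $S_*$ this means that they look the same from $\ell$. We call a probability measure on $S_*$ a *shock law* if it is stationary for the Markov process $T^{-\ell(\eta_t)}\eta_t$.

Our main results are the following. The first two hold for all $p>1/2$ and all $0\le\rho_-<\rho_+\le1$.

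**A. Uniqueness.** *We have $\hat\mu(S_*)=1$, and every measure $\mu$ on $S_*$ which is shift equivalent to all the $\mu_t$ is shift equivalent to $\hat\mu$. Moreover, $\hat\lambda$ is the only measure satisfying (1.2) which is invariant for the process seen from a second class particle.*

**B. Attraction.** *Let the initial configuration, possibly random and depending on $N$, satisfy*

$$h_0(Nx)/N\to\Lambda(x)\quad\text{in probability, for every }x\in\mathbb R. \tag{2.1}$$

*Then $\eta_N$, seen from the minimizer of $h_N(x)-\rho_*x$ on $[-2N,2N]\cap\mathbb Z$, converges in law to $T^{-\ell}\hat\mu$. If there is a second class particle with initial position $o(N)$, the configuration seen from it converges to $\hat\lambda$. For every fixed $\eta_0\in S_*$, the law of $T^{-\ell(\eta_t)}\eta_t$ converges to $T^{-\ell}\hat\mu$.*

**C. A counterexample.** *If $0<\rho_-<\rho_+<1$, there is an invariant shock measure in the sense of [9] which gives $S_*$ probability zero, and so is not shift equivalent to $\hat\mu$.*

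The only properties of $\hat\lambda$ we use are its invariance and (1.2).

All configurations will be driven by the same Poisson arrows. The bond $x=(x,x+1)$ carries right arrows at rate $p$ and left arrows at rate $q$. These replace $h(x)$ by $\max(h(x-1),h(x+1)-1)$ and by $\min(h(x-1)+1,h(x+1))$, respectively. A second class particle, whose position we denote by $X_t$, is the single discrepancy between two configurations evolving in this way. Three facts follow from the construction.

1. *Monotonicity.* An inequality $h\le h'+d$, with $d$ a real constant, is preserved.
2. *Finite speed.* Influence travels only along chains of arrows. The probability that a chain from a given bond covers a distance $n\ge2t$ in time $t$ is exponentially small in $n$.
3. *Arrow counts.* The change in $h(x)$ is at most the number of arrows on bond $x$.

## 3. Sharpness of the shock

In this section we prove a hydrodynamic limit with a polynomial error for arbitrary initial data, and then iterate it on decreasing scales. Constants depend only on $p$, $\rho_\pm$ and $\rho_*$. We call an event *overwhelmingly likely in $L$* if it fails with probability at most $C_nL^{-n}$ for every $n$.

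The comparison argument below is the usual one for monotone schemes [20]. Effective hydrodynamic estimates for special ASEP data appear in [21], and an iteration over scales was used for tilings in [22].

The Hopf–Lax semigroup for $\partial_th+j(\partial_xh)=0$ is

$$Q_tf(x)=\max_y\,[f(y)+w_t(x-y)],\qquad w_t(x)=\min_{0\le r\le1}[rx-j(r)t].$$

If $f$ has slopes in $[0,1]$, then so does $Q_tf$, and

$$Q_tf(x)=\max_y\Big[f(y)-\frac{(y-x+\gamma t)^2}{4\gamma t}\Big], \tag{3.1}$$

with all maximizers within $\gamma t$ of $x$. We first show that, *for every $h_0$ and $x$, it is overwhelmingly likely in $L$ that*

$$|h_L(x)-Q_Lh_0(x)|\le CL^{5/6}. \tag{3.2}$$

Consider a height function $b$ with Bernoulli increments of density $r$. The increment $b_\theta(0)-b_0(0)$ differs by at most $K$ from the average of $b_\theta(z)-b_0(z)$ over $z=1,\dots,K$. This average is a martingale, of $L^n$ norm $O(\sqrt\theta)$, minus the time integral of the average of $K$ instantaneous currents. By stationarity, the integral differs from $j(r)\theta$ by $O(\theta/\sqrt K)$ in $L^n$. Taking $K=\lceil\theta^{2/3}\rceil$, we find that

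$$|b_\theta(0)-b_0(0)+j(r)\theta|\le\theta^{3/4} \tag{3.3}$$

is overwhelmingly likely in $\theta$, uniformly in $r$.

Now divide $[0,L]$ into steps of length $\theta\asymp L^{2/3}$, and put $\sigma=L^{5/6}$. Let $U_s(z)$ solve $\partial_sU+j(\partial_zU)=0$, with slopes in $[0,1]$ and with a gradient whose Lipschitz constant is at most $C/\sigma$. Suppose that $h_s\le U_s+d$ within distance $3\theta$ of a site $z$. Start at time $s$ an independent Bernoulli height function $b$, of density $\partial_zU_s(z)$ and with $b(z)=0$. By Taylor's formula and Hoeffding's inequality, it is overwhelmingly likely that on this interval

$$h_s\le b+U_s(z)+d+C\theta^2/\sigma+\theta^{3/4}.$$

Monotonicity, finite speed and (3.3) then give $h_{s+\theta}(z)\le U_{s+\theta}(z)+d+CL^{1/2}$. There are $O(L^{1/3})$ steps and polynomially many relevant sites. Thus $h_0\le U_0$ makes $h_L(x)\le U_L(x)+CL^{5/6}$ overwhelmingly likely, and similarly for lower bounds.

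We apply this to the two solutions

$$h_0(y)+w_{s+\sigma}(z-y)\qquad\text{and}\qquad Q_{L+\sigma}h_0(x)-w_{L+\sigma-s}(x-z),$$

where $y$ is a maximizer for $Q_Lh_0(x)$. At $s=0$ the first lies below $h_0$, because $w_\sigma(z)\le\min(0,z)$, and the second lies above $h_0$. At $s=L$, $z=x$, both are within $C\sigma$ of $Q_Lh_0(x)$. This proves (3.2).

We next show that $Q_L$ turns a small error in height into a small error in slope. Let $\mathcal C(\delta,z)$ be the class of functions with slopes in $[0,1]$ which are within $\delta$ of $\rho_-$ to the left of $z$ and within $\delta$ of $\rho_+$ to its right. Put $c=\gamma\Delta/8$. Suppose that $f$ has slopes in $[0,1]$ and that $|f-u|\le d$ for some $u\in\mathcal C(\delta,z)$, where $\delta\le\kappa/4$ and $d/L$ is below a small constant. *Then*

$$Q_Lf\in\mathcal C\big(\delta+C\sqrt{d/L},\,z'\big)\quad\text{for some }z'\text{ with }|z'-z|\le L, \tag{3.4}$$

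*and the maximizers in (3.1) lie to the right of $z+cL$ when $x>z'$, and to the left of $z-cL$ when $x<z'$.*

To see this, let $y$ be a maximizer and put $r=(y-x+\gamma L)/2\gamma L$. Then $r=(Q_Lf)'(x)$ wherever the derivative exists, and for all real $k$,

$$u(y+k)-u(y)\le rk+k^2/4\gamma L+2d. \tag{3.5}$$

Adding (3.5) for $k$ and $-k$, with $k=2cL$, gives

$$u(y+k)+u(y-k)-2u(y)\le\Delta k/8+4d.$$

If $|y-z|\le cL$, the left side is at least $\Delta k/2-2\delta k\ge\Delta k/4$, which is impossible for small $d/L$. Hence $|y-z|>cL$. Taking $k=\pm\sqrt{dL}$ in (3.5) now shows that $r$ is within $\delta+C\sqrt{d/L}$ of $\rho_+$ if $y>z$, and of $\rho_-$ if $y<z$. Maximizers are nondecreasing in $x$, so the claim follows.

Say that $h$ is *$(\delta,d,z)$-regular* on an interval if it is within $d$ of a member of $\mathcal C(\delta,z)$ there. The following statement is the step which we shall iterate.

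*Let $h_0$ be $(\delta,d,z)$-regular on $[a-L^2,a+L^2]$, with $\delta$ and $d$ as above, and put $L'=L^{19/20}$. There is a $z'$, determined by $h_0$ and with $|z'-z|\le L$, for which the following are overwhelmingly likely in $L$:*

*(i) $h_L$ is $(\delta+C\sqrt{d/L},\,L'^{\,9/10},\,z')$-regular on $[a-L^2/2,a+L^2/2]$;*

*(ii) if $a=z$ and a second class particle satisfies $|X_0-z|\le cL/2$, then $|X_L-z'|\le cL'/2$.*

Counting the second class particle as a particle or as a hole changes $h$ by at most one, which does not affect any of our estimates.

For (i), extend $h_0$ outside the interval, parallel to the approximating function, and call the result $f$. Then apply (3.2) and (3.4), noting that $L^{5/6}=o(L'^{\,9/10})$.

For (ii) we use a priority argument as in [5,23]. Count $X$ as a hole. By regularity, the interval $(z+cL/2,z+cL]$ contains at least $M=\lceil L^{9/10}\rceil$ particles. Remove $M$ of them, and let $\tilde h_0$ be the resulting height, normalized to equal $h_0$ on the right. Put $\tilde f=f+\tilde h_0-h_0$.

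Statement (3.4) applies to both $f$ and $\tilde f$, and $0\le Q_L\tilde f-Q_Lf\le M$. Between the two corners the slopes differ by at least $\Delta/2$, so the corners are at most $2M/\Delta$ apart. At $x=z'+3M/\Delta$, both maxima in (3.1) are therefore attained to the right of $z+cL$, where $f=\tilde f$. By (3.2), $\tilde h_L(x)-h_L(x)\le CL^{5/6}<M/2$. Thus fewer than half of the $M$ discrepancies between these two systems lie to the right of $x$.

Regard these discrepancies and $X$ as $M+1$ second class particles, of which $X$ has the lowest priority. Let $k$ be the number of the others lying to the left of $X$, so that initially $k=0$. Given the unlabeled evolution, $k$ jumps to $k+1$ at rate $q$, and back at rate $p$, whenever the two particles concerned are neighbors. The weights $(q/p)^k$ are reversible for each such transition and dominate the initial law. Hence $k\ge M/2$ has probability at most $C(q/p)^{M/2}$.

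It follows that $X_L\le z'+3M/\Delta\le z'+cL'/2$ is overwhelmingly likely. The lower bound follows by reflecting space and exchanging particles with holes.

We can now prove the main estimate of this section. *Suppose that $\sup_x|h_0(x)-\Lambda(x)|\le\epsilon N$, with $\epsilon$ sufficiently small, and let $R\le N$. Write $\ell=\ell(\eta_N)$ and*

$$\mathcal E(x)=C\sqrt\epsilon\,|x|+C|x|^{39/40}+R,\qquad W=C(\epsilon N+N^{19/20}).$$

*Then each of the following is overwhelmingly likely in $R$:*

$$|h_N(\ell+x)-h_N(\ell)-\Lambda(x)|\le\mathcal E(x)\ \text{ for all }x,\qquad|\ell-VN|\le W+R; \tag{3.6}$$

$$|X_N-\ell|\le R,\quad\text{provided that }|X_0|\le cN/4; \tag{3.7}$$

*and, for any given site $a$ with $\pm(a-VN)\ge W$,*

$$|h_N(a+x)-h_N(a)-\rho_\pm x|\le\mathcal E(x)\quad\text{for }|x|\le N^{9/10}. \tag{3.8}$$

Write $R=C'B^2$, with $C'$ a large constant. We may assume that $B$ is large. By continuity we can choose $m\ge1$ and scales $L_{k+1}=L_k^{19/20}$ such that $L_0+\dots+L_m=N$ and $B\le L_m\le B^2$. Then $\sum_{i\ge k}L_i\le2L_k$. Put $t_k=L_0+\dots+L_{k-1}$.

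Starting from $z_0=0$, apply (i) and (ii) on each $[t_k,t_{k+1}]$, with the window centered at the current corner $z_k$. The Markov property allows this, and the failure probabilities sum to $O(B^{-n})$. At time $t_k$ the height is $(\delta_k,L_k,z_k)$-regular within distance $L_k^2$ of $z_k$, where

$$\delta_k\le C\sqrt\epsilon+CL_k^{-1/20}\le\kappa/4.$$

The final corner $z=z_{m+1}$ is within $2L_k$ of $z_k$. It is also overwhelmingly likely in $L_k$ that no bond of the $k$th window carries more than $4L_k$ arrows during $[t_k,N]$. Therefore

$$|h_N(z+x)-h_N(z)-\Lambda(x)|\le\delta_k|x|+CL_k\qquad\text{for }|x|\le L_k^2/2.$$

Given $x$, take the largest $k\le m$ for which this applies. Then $L_k^{-1/20}\le|x|^{-1/40}$, and either $L_k\le B^2$ or $L_k\le C|x|^{10/19}$. For $|x|>L_0^2/2$ we use instead the hypothesis on $h_0$, together with the overwhelmingly likely event that each bond $y$ carries at most $2N+|y|^{1/2}$ arrows during $[0,N]$. In all cases the error is at most

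$$C\sqrt\epsilon\,|x|+C|x|^{39/40}+CB^2.$$

Since $\Lambda(x)-\rho_*x\ge\kappa|x|$, this forces $|\ell-z|\le CB^2$. Recentering at $\ell$ gives the first part of (3.6), and (ii) gives (3.7).

The function $Q_{L_0}\Lambda$ has its corner at $VL_0$, so $|z_1-VL_0|\le C\epsilon N$. Hence all $z_k$ with $k\ge1$ lie within $W/2$ of $VN$, which completes (3.6). For (3.8), run the same iteration with every window centered at $a$. The scale selected for $|x|\le N^{9/10}$ has $k\ge1$, and $a$ and $a+x$ lie on the same side of $z_k$.

We record three consequences.

First, initial data satisfying (2.1) can be altered outside $[-K_NN,K_NN]$, with $K_N\to\infty$ slowly, so that the estimate applies with $\epsilon\to0$. By finite speed, with probability tending to one this changes nothing in any fixed macroscopic region. For a fixed $\eta_0\in S_*$, the arrow counts confine $\ell(\eta_N)$ to such a region, so the alteration does not change $\ell$ either.

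Second, letting $N\to\infty$ shows that under any shock law,

$$P\big(|h(x)-h(0)-\Lambda(x)|\le C|x|^{39/40}+R\ \text{ for all }x\big)\ge1-C_nR^{-n}. \tag{3.9}$$

In the same way, any law on $S_*$ with one second class particle which is stationary as seen from $\ell$ satisfies

$$P(|X-\ell|>R)\le C_nR^{-n}. \tag{3.10}$$

Third, let $\Gamma_R$ be the set of configurations with $h(x)-h(0)-\rho_*x\ge\kappa|x|/2-R$ for all $x$. For $\eta_0\in\Gamma_R$ and fixed $s$, the arrow counts confine $\ell(\eta_s)$ to a bounded window, with probability uniformly close to one. On $\Gamma_R$, therefore, the transition operator of the process seen from $\ell$ maps local functions to uniform limits of local functions. Suppose that the process seen from $\ell$ lies in $\Gamma_R$ with probability tending to one as $R\to\infty$, uniformly at large times. Then *weak limits of its time averages over $[N,2N]$ are stationary.* This remains true if further configurations, driven by the same arrows, are carried along.

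## 4. Uniqueness of the invariant shock

In this section we show that there is at most one shock law. The difficulty is that a shock, being located at a random place, might see an atypical environment. We overcome it by running all translates of the shock at once, so that together they sweep out the lattice. Comparing a stationary measure with its translates, and counting annihilations of discrepancies, are ideas from [24,25].

Suppose that there are two different shock laws. The positive and negative parts of their difference are stationary, so we may take the two laws $\mu_1,\mu_2$ to be mutually singular. Choose a translation invariant set $F$ with $\mu_1(F)=1$ and $\mu_2(F)=0$, and put

$$A_1=\{\eta:P_\eta(\eta_1\in F)=1\},\qquad A_2=\{\eta:P_\eta(\eta_1\in F)=0\}. \tag{4.1}$$

These sets are disjoint and translation invariant, and $\mu_i(A_i)=1$.

They are also *closed under right arrows*. Indeed, let $\eta'$ result from $\eta$ by a right arrow at bond $x$. With positive probability, such an arrow is the only one on the bonds $x-1,x,x+1$ during $[0,s]$. Conditioned on this, the evolution of $\eta$ after time $s$ is that of $\eta'$ conditioned on having no arrows on these bonds during $[0,s]$. The latter event has probability $e^{-3s}$. Letting $s\to0$ shows that $\eta\in A_i$ implies $\eta'\in A_i$.

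Fix a law $\lambda^*$ for a pair $\zeta=(\zeta^-,\zeta^+)$ which has marginals $\nu_{\rho_\pm}$ and is invariant under translations and under the coupled dynamics. Such a law exists by time averaging. Let $\zeta^{[a]}$ equal $\zeta^-$ on $(-\infty,a]$ and $\zeta^+$ on $(a,\infty)$. We shall prove that, *if $\mu$ is a shock law and $A$ is a translation invariant set, closed under right arrows, with $\mu(A)=1$, then*

$$\lambda^*(\zeta^{[0]}\in A)=1. \tag{4.2}$$

This cannot hold for both $A_1$ and $A_2$, so uniqueness will follow.

*Step 1: the family of translates.* Take $\eta$ with law $\mu$ and, independently, $\zeta$ with law $\lambda^*$. Evolve $\zeta$ and all the configurations $\eta^y=T^y\eta$, $y\in\mathbb Z$, with the same arrows. Write $\ell^y=\ell(\eta^y)$. At each time, the law of the system is unchanged if we translate by $-1$ and replace $y$ with $y+1$.

The initial heights $h^y(x)=h(x-y)$ satisfy

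$$0\le h^y-h^{y+1}\le1, \tag{4.3}$$

and monotonicity preserves this. Thus $h^y(x)-\rho_*x$ is within one of its minimum at $x=\ell^{y+1}$. By (3.9), $\ell^{y+1}-\ell^y$ has all moments, uniformly in time. The sequence $\ell^y-y$ is stationary in $y$, so the ergodic theorem gives $\ell^y/y\to1$ as $|y|\to\infty$.

Put $m^y=\max_{y'\le y}\ell^{y'}$ and $I^y=m^y-m^{y-1}$, so that $I^y\le|\ell^y-\ell^{y-1}|$. The intervals $(m^{y-1},m^y]$ partition $\mathbb Z$. Summing over the interval which contains the origin and using the symmetry, we get

$$\lambda^*(f)=E\sum_{m^{-1}<x\le m^0}f(T^{-x}\zeta)$$

for bounded $f$. When the sum is not empty, $m^0=\ell^0$. So, if the system is seen from $\ell^0$,

$$\lambda^*(f)=E\sum_{i=0}^{I^0-1}f(T^i\zeta). \tag{4.4}$$

Now choose the time uniformly in $[N,2N]$, view the system from $\ell^0$, and take a subsequential weak limit of $(\zeta,(\eta^y,\ell^y,I^y)_y)$. We keep the same notation for the limit, which has the following properties.

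- Each $T^{-\ell^y}\eta^y$ has law $\mu$.
- The system seen from $\ell^y$, with indices shifted by $y$, is stationary in $y$.
- Sums of $\eta^y-\eta^{y+1}$ over intervals are at most one in absolute value, by (4.3).
- If $I^y\ge1$, then $\ell^y>\ell^{y'}$ for all $y'<y$.
- Identity (4.4) holds, for continuous $f$ by uniform integrability, and hence for all bounded Borel $f$.

Let $G=\{I^0\ge1\}$. By the ergodic theorem, almost surely on $G$ the indices $y$ with $I^y\ge1$ have positive density, and therefore

$$\ell^y/y\to v>0\qquad(|y|\to\infty) \tag{4.5}$$

for some random $v$. By (4.4), the law of $\zeta$ restricted to $G$ is at most $\lambda^*$. In particular, on $G$ the configuration $\zeta^\pm$ has density $\rho_\pm$ in both directions.

*Step 2: ordering.* We claim that, in the limit, each pair $(\xi,\xi')$ of the form $(\eta^y,\eta^{y'})$, $(\eta^y,\zeta^+)$ or $(\zeta^-,\eta^y)$ is ordered site by site, in one direction or the other.

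Return to the system before the limit. Discrepancies between $\xi$ and $\xi'$ are never created, and they disappear by annihilation in pairs of opposite sign. Call a block of $R$ sites *mixed* if it contains both signs. In a mixed block, an annihilation occurs within unit time with probability at least $c_R>0$, since a suitable sequence of right arrows sorts both configurations in the block. So the expected time integral of the number of mixed blocks in a region is at most $C_R$ times the expected number of annihilations in a slightly larger region.

By finite speed, the expected number of annihilations in $[-KN,KN]$ during $[s,3N]$ is, up to $o(1)$, at most the expected number of sites of $[-(K+7)N,(K+7)N]$ with $\xi>\xi'$ at time $s$. Taking $s=0$ bounds it by $O(N)$. Hence, at a uniform time $s\in[N/2,N]$, the expected number of mixed blocks in $[-10N,10N]$ is $O_R(1)$.

In a block which is not mixed, the number of sites with $\xi>\xi'$ is the positive part of the difference of the particle numbers. Apply (3.8), with $\sqrt R$ in place of $R$, and use the stationarity of $\zeta^\pm$. For all but $o(N)$ blocks, this positive part has expectation $o(R)$, as $N\to\infty$ and then $R\to\infty$. The expected number of sites in $[-10N,10N]$ with $\xi>\xi'$ at time $s$ is therefore $o(N)$.

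It follows that only $o(N)$ annihilations are expected near $[-3N,3N]$ during $[N,2N+1]$. At a uniform time in $[N,2N]$, the probability of finding any mixed block in $[-3N,3N]$ thus tends to zero, for each $R$. By (3.6), $|\ell^0|\le5N/2$ with probability tending to one, and the claim follows.

Comparing densities, we see that in the limit $\zeta^-\le\eta^y\le\zeta^+$ on $G$. Also, by (4.3), $\eta^y$ and $\eta^{y+1}$ differ at no more than one site. We call this site $X^y$ when it exists.

*Step 3: the ends of the family.* By the last remark of Section 3, the limit law of $(\eta^0,\eta^1)$ is stationary as seen from $\ell^0$. So is its restriction to pairs with one discrepancy of a given sign. Thus (3.10) applies, and the Borel–Cantelli lemma gives $X^y-\ell^y=o(|y|)$. By (4.5), on $G$ we have $X^y\to\pm\infty$ as $y\to\pm\infty$.

The limits $\eta^{\pm\infty}=\lim_{y\to\pm\infty}\eta^y$ therefore exist on $G$. Each $\eta^y$ agrees with $\eta^{-\infty}$ far to the right and with $\eta^{+\infty}$ far to the left.

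Let $D$ be the set of sites where $\eta^{-\infty}\ne\zeta^+$. These two configurations are ordered and have the same density on the right, so $D$ has density zero there. For fixed $x$, the events $\{I^y\ge1,\ \ell^y+x\in D\}$ form a stationary sequence. If the one with $y=0$ occurs, then almost surely a positive density of those with $y>0$ occur. They give distinct points of $D$, and by (4.5) $D$ would have positive upper density on the right. Hence $D$ is empty. Arguing in the same way on the left, we obtain

$$\eta^{-\infty}=\zeta^+,\qquad\eta^{+\infty}=\zeta^-\qquad\text{on }G. \tag{4.6}$$

*Step 4: sorting.* Work on $G$ and fix a site $a$. By Step 3, the sum

$$n(y)=\sum_x\big(\eta^y(x)-\zeta^{[a]}(x)\big)$$

has finitely many nonzero terms, and $|n(y+1)-n(y)|\le1$. Each $\eta^y$ is comparable with $\eta^0$, so (4.6) gives $n(y)\to\pm\infty$ as $y\to\mp\infty$. Hence $n(y)=0$ for some $y$.

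Compared with $\zeta^{[a]}$, this $\eta^y$ has finitely many extra particles in $(-\infty,a]$ and equally many extra holes in $(a,\infty)$. Moving a particle to a hole on its right is a composition of right arrows. Since $\eta^y\in A$, it follows that $\zeta^{[a]}\in A$.

This holds on $G$ for every $a$. Taking for $f$ in (4.4) the indicator of $\{\zeta^{[0]}\notin A\}$, we obtain (4.2).

The argument extends to second class particles: *there is at most one law on $S_*$ with one second class particle which is stationary as seen from that particle.* If there were two, we could construct disjoint sets $A_1,A_2$ as in (4.1), now consisting of configurations with a second class particle. When this particle is replaced by a hole and the result is seen from $\ell$, both laws become the unique shock law. So there is a configuration $\eta$ with holes $x_1,x_2$ such that placing the second class particle at $x_i$ gives an element of $A_i$. Apply right arrows until an interval containing $x_1$ and $x_2$ is sorted, with holes first, then the second class particle, then particles. The result is the same in both cases, and would belong to $A_1\cap A_2$.

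## 5. Convergence to the invariant shock

To deduce A and B we must know that limit points at fixed times, and not only time averages, are stationary. We adapt to a moving viewpoint an argument of Mountford [26] and of Ramírez and Varadhan [27].

Let $\bar\tau_t$ be the configuration seen from the second class particle. We show that, *for every local function $f$ and every $s>0$,*

$$Ef(\bar\tau_{t+s})-Ef(\bar\tau_t)\to0\qquad(t\to\infty), \tag{5.1}$$

*uniformly in the initial configuration.*

Put

$$a(u)=\frac{s}{(t-u)\log\sqrt t}\qquad\text{for }0\le u\le t-\sqrt t,$$

and $a(u)=0$ afterwards. Then $\int a=s$, and $a\le1/4$ for large $t$. Add extra arrows, at $a(u)$ times the usual rates. A first system uses all the arrows, so at time $t$ it has the law of the original process at time $t+s$. A second system uses an extra arrow at time $u$ only if it lies within distance $10(t-u)$ of that system's second class particle.

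The arrows used by the second system have relative entropy at most

$$\int_0^t\big(20(t-u)+1\big)a(u)^2\,du\le\frac{Cs^2}{\log t}$$

with respect to the original arrows. By Pinsker's inequality, the second system at time $t$ is close in total variation to the original process at time $t$.

It remains to compare the two systems. For an integer $k\ge\sqrt t$, let $Y$ be the position of the second class particle of the second system at time $\max(t-k,0)$. Except with probability exponentially small in $k$, two things hold from then until time $t$: the particle stays within $3k$ of $Y$, and no chain of arrows leads from distance $6k$ to distance $4k$ from $Y$. An arrow left unused during $[t-k,t-k+1]$ then lies at distance at least $6k$ from $Y$, and cannot affect a fixed neighborhood of the particle at time $t$. Summing over $k$ proves (5.1).

Now assume (2.1), with a second class particle at distance $o(N)$ from the origin. Passing to subsequences and conditioning, we may take the initial data to be deterministic, and alter them as in Section 3. The process $\bar\tau_t$ is Feller, so by (5.1) every limit point of the law of $\bar\tau_N$ is stationary. By (3.6) and (3.7) it is carried by $S_*$. By Section 4 there is only one such law, say $\lambda_\infty$, and so $\bar\tau_N$ converges to it.

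Any measure with the asymptotics (1.2) satisfies (2.1), as one sees by averaging over long blocks. If it is also invariant as seen from the second class particle, it must therefore equal $\lambda_\infty$. In particular $\hat\lambda=\lambda_\infty$. Hence $\hat\mu(S_*)=1$, and $T^{-\ell}\hat\mu$ is the unique shock law. This proves A, and the part of B concerning the second class particle.

For the rest of B, put a second class particle in the first hole to the left of the origin. This hole is at distance $o(N)$, since $\rho_-<1$. By (3.7), with probability close to one, $\ell(\eta_N)$ is the minimizer within a fixed distance $R$ of $X_N$, and that is a local function of $\bar\tau_N$. Letting $R\to\infty$ gives convergence to $T^{-\ell}\hat\mu$. The first consequence noted in Section 3 identifies $\ell$ with the minimizers named in B.

Two statements of [9] are special cases. By B, the long time limit for product initial data, seen from the second class particle counted as a hole, is exactly $\hat\mu$. By A, counting that particle as a first class particle gives a shift equivalent measure. No criterion involving translation sums is needed.

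## 6. An invariant measure without asymptotic densities

In this section we prove C. The idea is that a product measure whose density oscillates slowly enough is invariant up to shift, and that randomizing the oscillations hides them from (1.2).

Let $0<\rho_-<\rho_+<1$. Consider profiles $r(x)$ equal to $\rho_+$ for $x\ge0$ and made of consecutive *dips* for $x<0$. Going left, the $k$th dip falls linearly to $\rho_-$ over $a_k$ sites, stays there for $b_k$ sites, and returns linearly to $\rho_+$ over $a_k$ sites. Put

$$n_k=\sum_{i\le k}(2a_i+b_i),\qquad a_1=1,\qquad a_{k+1}=2^{n_k^2}.$$

Let $r_k$ be the profile with the first $k$ dips replaced by $\rho_+$. Let $\pi$ and $\pi_k$ be the product measures with profiles $r$ and $r_k$, and let $P_t$ be the ASEP semigroup. Since $\|\nabla r_k\|_2^2\le4/a_{k+1}$, we have in total variation

$$\|T\pi_k-\pi_k\|\le Ca_{k+1}^{-1/2},\qquad\|\pi_kP_t-\pi_k\|\le Ct\,a_{k+1}^{-1/2}. \tag{6.1}$$

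The first bound is Pinsker's inequality. For the second, keep only finitely many dips; the general case follows by weak limits. The measure then has a local density $g$ with respect to $\nu_{\rho_+}$. The distance is at most $t\,\nu_{\rho_+}(|\mathcal L^*g|)$, where $\mathcal L^*$ is the generator with $p$ and $q$ interchanged. Under $g\nu_{\rho_+}$, the function $\mathcal L^*g/g$ has mean zero and is a sum of one-dependent terms, the $x$th being bounded by $C|\nabla r_k(x)|$. Its $L^1$ norm is therefore at most $C\|\nabla r_k\|_2$.

Let $\phi$ be translation invariant, with $0\le\phi\le1$. The density $g_k=d\pi/d\pi_k$ depends on the sites of $(-n_k,0)$ and is at most $C^{n_k}$. By (6.1), replacing $g_k$ with its translate by $i$ changes $\pi_k(g_k\phi)$ by at most $iC^{n_k+1}a_{k+1}^{-1/2}$. The translates to the right by $n_k,2n_k,\dots,mn_k$ are independent under $\pi_k$, and have mean one. Averaging over them gives

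$$|\pi(\phi)-\pi_k(\phi)|\le C^{n_k+1}\big(m^{-1/2}+mn_ka_{k+1}^{-1/2}\big).$$

With $m=\lceil a_{k+1}^{1/4}\rceil$ this tends to zero as $k\to\infty$.

Apply this to $\phi=1_A$ and to $\phi=P_t1_A$, where $A$ is translation invariant, and use (6.1). We find $\pi P_t(A)=\pi(A)$. Thus $\pi$, and any mixture of such measures, is shift equivalent to its evolution, whatever the $b_k$ may be.

We now choose the $b_k$ at random. Apart from the first descent, $r=\rho_-$ on the negative axis outside the zones $Z_k=[-n_k-a_{k+1},-n_k+a_k]$. Given $b_1,\dots,b_{k-1}$, select $k^2$ values of $b_k$ for which the resulting zones $Z_k$ are disjoint, and pick one uniformly. Then $P(x\in Z_k)\le k^{-2}$ for all $x$, and for fixed $k$ this probability vanishes when $|x|$ is large. Hence $P(r(x)\ne\rho_-)\to0$ as $x\to-\infty$.

The mixture $\mu=E\pi$ therefore has the asymptotics (1.2), and is an invariant shock measure. But the particle density on $[-n_k-a_{k+1},0]$ tends almost surely to $(\rho_-+\rho_+)/2$, so $\mu(S_*)=0$.

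## 7. Shocks in other exclusion models

Result B is local, so it also applies to finite systems. Consider a stationary Markov process containing the sites $1,\dots,N$, with ASEP dynamics on the bonds between them and an arbitrary mechanism acting on the two end sites. Suppose that, in law and uniformly for $x\in[0,1]$,

$$h(Nx)/N\to\Lambda(x-U)-\Lambda(-U), \tag{7.1}$$

where $U$ is a random point of $(0,1)$. Let $\ell_N$ minimize $h(x)-\rho_*x$ on $\{0,\dots,N\}$. *Then the steady state seen from $\ell_N$ converges to $T^{-\ell}\hat\mu$.*

To prove this, restrict to $\epsilon N\le\ell_N\le(1-\epsilon)N$, recenter at $\ell_N$, and run the process for a time $n=\epsilon N/10$. By finite speed it agrees on $[-2n,2n]$ with an infinite system satisfying (2.1). By B, the configuration seen from the minimizer in this window has the stated limit, and by (3.6) that minimizer lies at $Vn+o(n)$. By stationarity, (7.1) holds again at time $n$, so a minimizer well inside the window is the global one. Finally let $\epsilon\to0$.

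Our first example is the open system, with particles entering at site $1$ and leaving at site $N$, both at rate $\alpha<\gamma/2$. Theorem 1.6 of [15] gives (7.1), with $U$ uniform, $\rho_-=\alpha/\gamma$ and $\rho_+=1-\rho_-$. (It is stated for finite dimensional distributions, which suffices for Lipschitz functions.) So the shock of the open system is that of $\hat\mu$, for every $p>1/2$.

Our second example is the ring of [10], with $N$ sites, density tending to $\rho$, and the rates across the bond $(N,1)$ multiplied by $\beta\in(0,1)$. Consider first one such bond on $\mathbb Z$, with the step initial height $\min(x,0)$. This is the lowest height function with $h(0)=0$, so by monotonicity the integrated current through the bond is subadditive. Its time average therefore converges to a constant $J\le\beta p$.

Assume that $J<j(\rho)$. This holds if $\beta p<j(\rho)$, and by [28] it holds for every $\beta<1$ when $p=1$ and $\rho=1/2$. Let $\rho_-<\rho_+$ be the roots of $j(r)=J$. *Then (7.1) holds, and so the shock on the ring is again that of $\hat\mu$.* The hydrodynamics of a blockage is studied in [29,30]; we give a direct derivation of what we need.

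By (3.2) and finite speed, any subsequential limit $H(x,t)$ of $h_{Nt}(Nx)/N$ obeys the Hopf–Lax formula locally, away from slow bonds. Consider a space-time rectangle whose interior contains no slow bond. There,

$$H(x,t)=\sup_{(y,s)}\,[H(y,s)+w_{t-s}(x-y)], \tag{7.2}$$

the supremum being over boundary points with $s<t$. One inequality follows by moving along straight segments, and the other by following maximizers backwards. We also have

$$\sup_{s>0}\,[Js+w_s(x)]=\Theta(x):=\min(\rho_-x,\rho_+x), \tag{7.3}$$

attained for $x\ne0$ at $s=|x|/j'(\rho_-)$.

For the step on $\mathbb Z$ we have $H(0,t)=-Jt$. Then (7.2) and (7.3) give $H(x,t)=\Theta(x)-Jt$ for $|x|\le j'(\rho_-)t$. By monotonicity and finite speed, any configuration with profile $\Theta$ near a slow bond thus descends there at speed $J$ for a short macroscopic time.

On the ring, consider the profile

$$\Phi(x)=\max\big(\rho_-x,\ \rho+\rho_+(x-1)\big),\qquad0\le x\le1,$$

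extended by $\Phi(x+1)=\Phi(x)+\rho$. It is a translate of $\Theta$ near each slow bond, and $Q_t\Phi=\Phi-Jt$ elsewhere for small $t$. So it descends at speed $J$ for all macroscopic times. Any two heights on the ring with $h(0)=0$ differ by at most $N$, and monotonicity then shows that the stationary current tends to $J$.

In the steady state, the integrated current through the slow bond over a short time $\epsilon N$ is at most that for the step, which is $J\epsilon N+o(N)$. Its mean is also $J\epsilon N+o(N)$, so it concentrates at this value. Every limit $H$ therefore has $H(0,t)=-Jt$ and $H(1,t)=\rho-Jt$ for all real $t$.

Apply (7.2) on $[0,1]\times[-t,0]$. The bottom side contributes at most $2+(J-\gamma/4)t$, which tends to $-\infty$. By (7.3), $H(x,0)=\Phi(x)$. This is (7.1), with $U=(\rho_+-\rho)/\Delta$.

We turn finally to longer jumps. Let particles jump by $z$ at rate $p(z)$, where $p(z)=0$ for $|z|>K$, $p(1)+p(-1)>0$, and $\gamma=\sum zp(z)>0$. *For all $\rho_-<\rho_+$, the estimate (3.6) holds, and there is a shock law, which satisfies (3.9).* Constants now depend on the rates $p(\cdot)$.

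Rescale time so that $\sum z^2p(z)\le1$. Finite speed, the arrow counts and (3.3) then hold as before. Monotonicity fails, but apart from (ii) it entered Section 3 only in the comparison step for (3.2). There the following substitute is enough: if $h_0\le h_0'+d$ on $[-3\theta,3\theta]$, it is overwhelmingly likely in $\theta$ that

$$h_\theta(0)\le h_\theta'(0)+d+\theta^{3/4}. \tag{7.4}$$

This is a quantitative form of the stability estimate of [17], and we prove it by their method of labeling discrepancies.

By finite speed we may assume that the two configurations agree outside the interval. Label the $O(\theta)$ positive discrepancies, keeping the labels in spatial order. At an annihilation, choose uniformly one of the labels within distance $K$ of the interval spanned by the jump, delete it, and reassign the others in order. The *level* of a label is the value of $h-h'$ at its site. The maximum of $h-h'$ is either a level or the constant value at $-\infty$.

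A level changes only by bounded amounts, and only on two kinds of occasion:

1. an annihilation occurs within distance $K$ of the label;
2. a jump spans both the label and a negative discrepancy.

On each occasion of the first kind the label is deleted with probability at least $1/(3K+1)$, so the number of these has a geometric tail. Occasions of the second kind require a negative discrepancy within distance $K$. From such a state, with probability bounded below, nearest neighbor arrows sort the interval between the two within unit time, and so produce an occasion of the first kind.

It is thus overwhelmingly likely that all occasions for a given label fall within $\theta^{1/4}$ unit time intervals. Jumps near the label occur at a bounded rate, so it is also overwhelmingly likely that each such interval contains at most $\theta^{1/4}$ occasions. No level then rises by more than $C\theta^{1/2}$, which proves (7.4).

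With (7.4) we recover (3.2), statement (i), and (3.6). Start from a configuration with $|h_0-\Lambda|\le1$. By (3.6) and the last remark of Section 3, any limit of the time averages seen from $\ell$ is stationary and satisfies (3.9), so it is a shock law.

For longer jumps we have proved neither uniqueness nor the limits (1.2); the argument of Section 4 depends on the exact bound (4.3). We have also not treated the ring with a slow second class particle, the remaining model considered in [9].
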